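\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\title{CM abelian varieties: scalar coverings, connectedness and homotheties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\gal}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\simc}{\mathrm{sc}}
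\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
Clark and Saia proved that the CM fibers of $X_1(M,N) \ra X_0(M,N)$ are connected. We treat the analogous coverings for abelian varieties of any dimension $g$ with any level structure. For each CM abelian variety we determine exactly the largest number of points in a fiber. This number is at most $2^{g-1}$, and the bound is attained for every $g$. For a generic CM type it is $1$ if $g$ is odd and $2$ if $g$ is even. Without the CM hypothesis, we show that the fibers are connected at all levels prime to a set of primes of density zero, and we prove Lang's conjecture on homotheties for abelian varieties with geometric endomorphism ring $\Z$.
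\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Results}
In \cite{CS}, Clark and Saia finished the description, begun in \cite{Clark}, of the CM points on the modular curves $X_0(M,N)$ and $X_1(M,N)$. Information passes from the first family to the second through \cite[Thm. 1.1]{CS}: over a closed CM point, the fiber of $X_1(M,N) \ra X_0(M,N)$ has only one point. That theorem is confined to dimension one, to one family of level structures and to CM points. Here we remove the first two restrictions, obtaining an exact formula and the optimal bound, and we remove the third in part.

Write $\gal_F$ for the absolute Galois group of a field $F$, and let $Z = \widehat{\Z}^{\times}$ be the group of scalars in $\GSp_{2g}(\widehat{\Z})$. Let $U \subseteq \GSp_{2g}(\widehat{\Z})$ be an open subgroup containing $-1$. We say that $U$ has level $N$ if it contains the principal congruence subgroup $U(N)$. Let $\cA(U)_{/\Q}$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$ with $U$-level structure. We call
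\[ \pi: \cA(U) \ra \cA(UZ) \]
a \textbf{scalar covering}. Away from the cusps, $X_1(M,N) \ra X_0(M,N)$ is a scalar covering. So is, in any dimension, the map that replaces a torsion point $\pm P$ by the subgroup it generates. For a closed point $x \in \cA(UZ)$, let $r_{\pi}(x)$ be the number of closed points above $x$.

Let $A_{/\Qb}$ be a CM abelian variety of dimension $g$. Choose a product of CM fields $K \subseteq \End(A) \otimes \Q$ of degree $2g$, and let $\Phi \subset \Hom(K,\Qb)$ be the CM type. Let $\cC$ be the $\gal_{\Q}$-orbit of $\Phi$. The reflex field $E$ is the fixed field of the stabilizer of $\Phi$, and $E^+$ denotes its maximal real subfield. Let $\Lambda$ be the abelian group with generators $\omega$ and $[\Psi]$, for $\Psi \in \cC$, and relations
\begin{equation}
\label{RELATIONS}
\sum_{\Psi \in \cC, \ \varphi \in \Psi} [\Psi] = \omega \qquad (\varphi \in \Hom(K,\Qb)).
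\end{equation}
It is a $\gal_{\Q}$-module in which $\omega$ is fixed. Since $H^2(\Q,\Z) = \Hom(\gal_{\Q},\Q/\Z)$, the group
\[ \Theta_A \coloneqq \ker\bigl(H^2(\Q,\Z) \xrightarrow{\ 1 \mapsto \omega\ } H^2(\Q,\Lambda)\bigr) \]
is the character group of an abelian extension $\Omega_A/\Q$. We call $\Omega_A$ the \textbf{component field} of $A$.

\begin{thm}
\label{MAIN}
Let $(A,\lambda)$ be a principally polarized CM abelian variety of dimension $g$. Let $U$ have level $N$, and let $x \in \cA(UZ)$ be a closed point with underlying variety $(A,\lambda)$.
\begin{itemize}
\item[a)] The number $r_{\pi}(x)$ divides $[\Omega_A \cap \Q(\zeta_N):\Q]$. If $U = \pm U(N)$ and $N$ is sufficiently divisible, then $r_{\pi}(x) = [\Omega_A:\Q]$.
\item[b)] We have $\Omega_A \subseteq E^+$, and $\Gal((E \cap \Q^{\mathrm{ab}})/\Omega_A)$ is killed by $2$.
\item[c)] We have $r_{\pi}(x) \leq 2^{g-1}$. For every $g$, equality holds for some $A$, $U$ and $x$.
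\end{itemize}
\end{thm}

For $g = 1$ this gives \cite[Thm. 1.1]{CS}, including its ramification indices and residual degrees (Remark \ref{GONE}). In every dimension it shows that the fiber is connected when $N$ is prime to $\disc K$. The next result shows how the answer varies with $A$.

\begin{thm}
\label{SECOND}
Let $A$ be a CM abelian variety of dimension $g$.
\begin{itemize}
\item[a)] Suppose that the Galois closure of $K$ has the largest possible group, $\{\pm 1\} \wr S_g$. Then $\Omega_A = \Q$ if $g$ is odd, and $\Omega_A = \Q(\sqrt{\disc K}) \neq \Q$ if $g$ is even.
\item[b)] If $g = 2$, then $\Omega_A = \Q$ if and only if $A$ is isogenous to the square of an elliptic curve.
\item[c)] If $A$ is simple, then $\log [\Omega_A:\Q] \ll g/\sqrt{\log 2g}$. For every $g = 3^j$ with $j \geq 2$, there is a simple $A$ with $\log [\Omega_A:\Q] \gg g/\sqrt{\log 2g}$. The implied constants are absolute.
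\end{itemize}
\end{thm}

For points without CM we prove the following.

\begin{thm}
\label{NONCM}
Let $A$ be a nonzero abelian variety over a number field $F$, and let $\Gamma$ be the image of $\gal_F$ in the automorphism group of its adelic Tate module.
\begin{itemize}
\item[a)] There is a set $\Sigma$ of primes, of natural density zero, such that $\Gamma \supseteq \prod_{\ell \notin \Sigma} \Z_{\ell}^{\times}$.
\item[b)] If $\End(A_{\overline{F}}) = \Z$, then $\Gamma$ contains an open subgroup of $\widehat{\Z}^{\times}$.
\end{itemize}
Consequently, let $\lambda$ be a principal polarization of $A$ over $F$ and let $x$ have underlying variety $(A,\lambda)$. Then $r_{\pi}(x) = 1$ at every level prime to $\Sigma$, and in case b) the numbers $r_{\pi}(x)$ are bounded independently of $U$.
\end{thm}

Lang conjectured that the conclusion of part b) holds for all abelian varieties \cite{Lang}. We do not prove this: when $\End(A_{\overline{F}}) \neq \Z$, our argument does not show that $\Sigma$ is finite.

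\subsection{Review of the $g = 1$ case and of work on homotheties}
For discriminants $\Delta < -4$, the proof in \cite[Thm. 1.2]{Clark} reduces to full level. It then compares the size of the Galois image, known from work of Bourdon and Clark \cite{BC}, with the degree of a ring class field. For $\Delta \in \{-3,-4\}$, the proof in \cite{CS} also keeps track of the additional twists. Saia carried the study of the CM locus over to Shimura curves \cite{Saia}.

In higher dimension, the closest earlier work concerns scalars in Galois images. Bogomolov showed that each $\ell$-adic image contains an open subgroup of $\Z_{\ell}^{\times}$ \cite{Bogomolov}. Serre showed that $\Gamma$ contains the $c$th powers in $\widehat{\Z}^{\times}$ for some $c \geq 1$ \cite{SerreIV}. Wintenberger proved Lang's conjecture when $g \leq 4$ or when the Mumford--Tate conjecture holds for $A$ \cite[Cor. 1]{Wintenberger}. This covers CM varieties, for which explicit bounds on the Galois image were given by Eckstein (see \cite[Thm. 5.3]{GM}) and by Lombardo \cite{Lombardo}. What is new in Theorem \ref{MAIN} is the exact value over the field of moduli, and with it the optimal bound in terms of $g$.

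When $\End(A_{\overline{F}}) = \Z$, Pink proved the Mumford--Tate conjecture outside the dimensions $g = 4,10,16,32,64,108,126,\ldots$ \cite[Thm. 5.14]{Pink}. Theorem \ref{NONCM}b) holds in every dimension and does not use that conjecture.

\subsection{The $g \geq 2$ case}
The argument has four steps.

\smallskip\noindent
\textbf{Step 1}: In \S 2 we express $r_{\pi}(x)$ in terms of a group $H(A)$ of scalars attached to the field of moduli. No model is chosen, so extra automorphisms need no separate treatment.

\smallskip\noindent
\textbf{Step 2}: In \S 3 we compute $H(A)$ for CM varieties, using the main theorem of complex multiplication and global duality for tori.

\smallskip\noindent
\textbf{Step 3}: In \S 4 we bound $\Theta_A$ from above and from below. The upper bound comes from the classical fact that a Hodge cocharacter and its complex conjugate add up to the weight. Wintenberger's argument rests on the same fact.

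\smallskip\noindent
\textbf{Step 4}: In \S\S 5--7 we replace the Mumford--Tate torus by Serre's Frobenius tori, and we study the Kummer classes of Frobenius elements. Fixing a Frobenius element and varying $\ell$ is an idea of Larsen and Pink \cite{LP92}. The use of the crystalline Frobenius to show that Galois permutes the simple factors transitively comes from Pink \cite{Pink}.

\section{Fibers of Scalar Coverings}
\noindent
A $\Qb$-point of $\cA(U)$ is an isomorphism class of triples $(A,\lambda,\eta U)$. Here $\eta: \widehat{\Z}^{2g} \ra TA$ is a symplectic similitude onto the adelic Tate module. An element $\sigma \in \gal_{\Q}$ sends this triple to $(\sigma A,\sigma \lambda,\sigma \eta U)$. The map $\pi$ is the quotient by the finite group $D_U \coloneqq Z/(Z \cap U)$.

Fix $(A,\lambda)$. Let $W$ be the group of pairs $(\sigma,f)$, where $\sigma \in \gal_{\Q}$ and $f: (\sigma A,\sigma \lambda) \ra (A,\lambda)$ is an isomorphism. It acts on $TA$ by $P \mapsto f(\sigma P)$. If $(A,\lambda)$ has a model over a number field $F$, then $W$ contains $\gal_F$ with finite index, because $\Aut(A,\lambda)$ is finite. So $W$ is profinite. Let $H(A) \subseteq Z$ be the closed subgroup of scalars in the image of $W$.

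\begin{lemma}
\label{FIBERS}
Let $x \in \cA(UZ)$ be the closed point underlying $(A,\lambda,\eta UZ)$.
\begin{itemize}
\item[a)] The number $r_{\pi}(x)$ divides $[Z:H(A)(Z \cap U)]$.
\item[b)] If $[Z:H(A)]$ is finite and $U = \pm U(N)$ with $N$ sufficiently divisible, then $r_{\pi}(x) = [Z:H(A)]$.
\item[c)] Every point above $x$ has residual degree $\# D_U/(e_{\pi}(x) r_{\pi}(x))$, where
\[ e_{\pi}(x) = [\Aut(A,\lambda,\eta UZ):\Aut(A,\lambda,\eta U)] \]
is the order of its inertia group.
\end{itemize}
\end{lemma}
\begin{proof}
The group $Z$ acts transitively on the closed points above $x$. The stabilizer of the one underlying $(A,\lambda,\eta U)$ is
\[ \{ z \in Z \mid \eta^{-1} w \eta \in zU \text{ for some } w \in W \}. \]
It contains $H(A)(Z \cap U)$, which gives a). For $U = \pm U(N)$ the stabilizer consists of the scalars that agree on $A[N]$ with an element of $W$. Since $W$ is compact, these groups decrease to $H(A)$, which gives b). The stabilizer in $D_U$ of the geometric point $(A,\lambda,\eta U)$ is the image of $\Aut(A,\lambda,\eta UZ) \ra UZ/U = D_U$. Counting the geometric fiber gives c).
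\end{proof}

The last assertion of Theorem \ref{NONCM} follows from its parts a) and b) by Lemma \ref{FIBERS}a), since $H(A) \supseteq \Gamma \cap Z$.

\begin{remark}
\label{GONE}
For $X_1(M,N) \ra X_0(M,N)$ we have $D_U = (\Z/N\Z)^{\times}/\{\pm 1\}$, which is trivial for $N \leq 3$. For $N \geq 4$ we have $\Aut(A,\lambda,\eta U) = \{\pm 1\}$. Then $e_{\pi}(x) = 1$ unless $x$ is an elliptic point, in which case $e_{\pi}(x)$ is $2$ or $3$. There are no elliptic points when $M \geq 2$, since a unit other than $\pm 1$ is not a scalar modulo $M$. Theorem \ref{MAIN}c) gives $r_{\pi}(x) = 1$ at CM points, so the residual degree is $\phi(N)/(2e_{\pi}(x))$. This is \cite[Thm. 1.1]{CS}.
\end{remark}

\section{The Component Field of a CM Abelian Variety}
\noindent
In this section and the next, $A$ has CM. We write $c$ for complex conjugation and $\overline{\Psi} = c\Psi$. The map $\tau \mapsto \tau \Phi$ identifies $\Hom(E,\Qb)$ with $\cC$. The reflex norm $N_{\Phi}: \Res_{E/\Q} \Gm \ra \Res_{K/\Q} \Gm$ is given by
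\[ \varphi(N_{\Phi}(s)) = \prod_{\tau: \ \varphi \in \tau \Phi} \tau(s). \]
We use the main theorem of complex multiplication in the following form \cite[Thm. 3.10]{MilneCM}.

\begin{thm}[Shimura--Taniyama]
\label{ST}
Let $\sigma \in \gal_E$, and let $s \in \A_{E,f}^{\times}$ be a finite idele with Artin symbol $\sigma|_{E^{\mathrm{ab}}}$. There is a $K$-linear quasi-isogeny $\alpha: A \ra \sigma A$ such that $\alpha(N_{\Phi}(s)P) = \sigma P$ for all $P \in TA \otimes \Q$.
\end{thm}

\begin{lemma}
\label{IDELIC}
We have $H(A) = Z \cap K^{\times} N_{\Phi}(\A_{E,f}^{\times})$.
\end{lemma}
\begin{proof}
Suppose that $(\sigma,f) \in W$ acts as the scalar $z$. Scalars commute with $K$, so $f$ is $K$-linear. Hence $\sigma \Phi = \Phi$, that is, $\sigma \in \gal_E$. As $E$ is totally imaginary, $\sigma|_{E^{\mathrm{ab}}}$ is the Artin symbol of a finite idele $s$. Take $\alpha$ as in Theorem \ref{ST}. Then $f \alpha$ commutes with $K$, so it lies in $K^{\times}$, and $z = (f\alpha) N_{\Phi}(s)$.

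Conversely, let $N_{\Phi}(s) = kz$ with $k \in K^{\times}$ and $z \in Z$. Choose $\sigma$ and $\alpha$ as in Theorem \ref{ST}. Then $\alpha k$ carries $TA$ onto $T(\sigma A)$, so it is an isomorphism. Its inverse $f$ satisfies $f(\sigma P) = zP$. Comparing Weil pairings shows that $(\sigma \lambda)^{-1} \circ f^* \lambda$ acts on $T(\sigma A)$ as a scalar in $\widehat{\Z}^{\times}$. Being an endomorphism, it is $\pm 1$, and it is $1$ because both maps are polarizations. So $(\sigma,f) \in W$.
\end{proof}

Class field theory identifies $H^2(\Q,\Z)$ with the character group of $Z$.

\begin{thm}
\label{DUAL}
The characters of $Z$ that vanish on $H(A)$ are exactly the elements of $\Theta_A$.
\end{thm}
\begin{proof}
Step 1: Let $T \subseteq \Res_{K/\Q} \Gm$ be the image of the homomorphism $(s,z) \mapsto N_{\Phi}(s) z^{-1}$ on $\Res_{E/\Q} \Gm \times \Gm$. On characters this homomorphism is
\[ \psi: \Z[\Hom(K,\Qb)] \ra \Z[\cC] \oplus \Z\omega, \qquad \varphi \mapsto \sum_{\Psi \ni \varphi} [\Psi] - \omega. \]
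The image $X$ of $\psi$ is the character group of $T$, and the cokernel is $\Lambda$. By Shapiro's lemma we get an exact sequence
\begin{equation}
\label{LES}
H^2(\Q,X) \ra H^2(E,\Z) \oplus H^2(\Q,\Z) \ra H^2(\Q,\Lambda).
\end{equation}
In an element of $X$, the coefficients of $[\Psi]$, $[\overline{\Psi}]$ and $\omega$ add up to zero for every $\Psi$. So a $c$-invariant element is an integer multiple of $\sum_{\Psi} [\Psi] - 2\omega = (1+c)\psi(\varphi)$. Therefore $H^2(\R,X) = 0$.

Step 2: Every $k \in T(\Q)$ has $k\overline{k} \in \Q^{\times}$, so only finitely many such $k$ are units of $K$. Thus $T(\Q)$ is discrete in $T(\A_f)$. By finiteness of class numbers, $T(\A_f)/T(\Q)$ is profinite and the image of $\A_{E,f}^{\times}$ in it is closed. Let $C$ be the quotient by this image. Since $K^{\times} \cap T(\A_f) = T(\Q)$, Lemma \ref{IDELIC} says that $H(A)$ is the kernel of $Z \ra C$. So the characters of $Z/H(A)$ are the restrictions of the characters of $C$.

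Step 3: Each $\xi \in H^2(\Q,X)$ defines a character $\chi_{\xi}(t) = \sum_v \operatorname{inv}_v(t_v \cup \xi)$ of $T(\A)/T(\Q)$. By Tate--Nakayama duality, every continuous character of finite order has this form \cite[Cor. I.4.7, Thm. I.4.20]{MilneADT}. By Step 1, $\chi_{\xi}$ vanishes on $T(\R)$. So the $\chi_{\xi}$ are exactly the characters of $T(\A_f)/T(\Q)$.

Let $(\xi_1,\xi_2)$ be the image of $\xi$ in (\ref{LES}), viewed as a pair of idele class characters. Functoriality gives
\[ \chi_{\xi}(N_{\Phi}(s)z^{-1}) = \xi_1(s) + \xi_2(z). \]
Thus $\chi_{\xi}$ factors through $C$ if and only if $\xi_1 = 0$, and its restriction to $Z$ is $-\xi_2$. By (\ref{LES}), a pair $(0,\xi_2)$ arises from some $\xi$ if and only if $\xi_2 \in \Theta_A$.
\end{proof}

\section{Bounds and Examples}

\subsection{Upper and lower bounds for $\Theta_A$}

\begin{lemma}
\label{TESTS}
Let $F$ be a number field and let $j \in \Z$.
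\begin{itemize}
\item[a)] If some $\gal_F$-equivariant homomorphism $\Lambda \ra \Z$ takes $\omega$ to $j$, then $j\theta$ vanishes on $\gal_F$ for all $\theta \in \Theta_A$.
\item[b)] If some $u \in \Lambda^{\gal_F}$ has $\cores_{F/\Q} u = j\omega$, then $j\theta \in \Theta_A$ for every character $\theta$ of $\gal_{\Q}$ that vanishes on $\gal_F$.
\end{itemize}
\end{lemma}
\begin{proof}
For a), restrict the relation $\theta \cup \omega = 0$ to $\gal_F$ and apply the homomorphism. For b), we have $j\theta \cup \omega = \cores_{F/\Q}(\res \theta \cup u) = 0$.
\end{proof}

\begin{prop}
\label{DISC}
Let $K'$ be a direct factor of the algebra $K$, of degree $2h$ with $h$ even. Then $\sqrt{\disc K'} \in \Omega_A$.
\end{prop}
\begin{proof}
Define $\Lambda'$ by the relations (\ref{RELATIONS}), using all $2^h$ CM types of $K'$. Sending a type of $K'$ to the sum of its extensions in $\cC$ gives an equivariant map $\Lambda' \ra \Lambda$ that preserves $\omega$.

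We claim that $\Lambda'$ is torsion-free. Fix a type $\Psi_0 = \{\varphi_1,\ldots,\varphi_h\}$, and let $\Psi_i$ be obtained from it by conjugating $\varphi_i$. The relations are equivalent to those for $\overline{\varphi}_1,\ldots,\overline{\varphi}_h$ together with $\sum_{\Psi} [\Psi] = 2\omega$. The relation for $\overline{\varphi}_i$ eliminates $[\Psi_i]$, and the last relation eliminates $[\Psi_0]$. So $\Lambda'$ is free on the remaining generators.

The types of $K'$ fall into two classes, two types being in the same class when they differ in an even number of places. Let $s_0, s_1 \in \Lambda'$ be the sums over the two classes. Adding the relations for $\varphi_1,\ldots,\varphi_h$ gives
\[ \sum_{\Psi} \#(\Psi \cap \Psi_0) [\Psi] = h\omega. \]
Since $h$ is even, the sum over the class not containing $\Psi_0$ lies in $2\Lambda'$. As $\Psi_0$ was arbitrary, $s_i = 2u_i$ for unique $u_0,u_1 \in \Lambda'$, and $u_0 + u_1 = \omega$.

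An element of $\gal_{\Q}$ exchanges the two classes exactly when it permutes $\Hom(K',\Qb)$ oddly, that is, when it moves $\sqrt{\disc K'}$. If $F = \Q(\sqrt{\disc K'})$ is not $\Q$, we therefore have $\cores_{F/\Q} u_0 = \omega$, and Lemma \ref{TESTS}b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
b) Send $[\Phi]$, $[\overline{\Phi}]$ and $\omega$ to $1$, and send the other generators to $0$. This respects (\ref{RELATIONS}) and is $\gal_{E^+}$-equivariant. So $\Omega_A \subseteq E^+$ by Lemma \ref{TESTS}a). Next, $\cores_{E/\Q} [\Phi] = \sum_{\Psi} [\Psi] = 2\omega$. By Lemma \ref{TESTS}b), $\Theta_A$ contains $2\theta$ for every character $\theta$ of $\Gal((E \cap \Q^{\mathrm{ab}})/\Q)$.

a) By Theorem \ref{DUAL}, $H(A)$ corresponds to $\Gal(\Q^{\mathrm{ab}}/\Omega_A)$, which has finite index by b). The group $Z \cap U$ contains the subgroup corresponding to $\Gal(\Q^{\mathrm{ab}}/\Q(\zeta_N))$. Now apply Lemma \ref{FIBERS}.

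c) There are $2^g$ CM types of $K$, so $[E^+:\Q] = \# \cC/2 \leq 2^{g-1}$. For equality, take distinct primes $p_1,\ldots,p_g$, and let $A$ be a product of elliptic curves with CM by the fields $\Q(\sqrt{-p_i})$. By Proposition \ref{DISC}, $\Omega_A$ contains $\sqrt{p_ip_j}$ for all $i \neq j$, so it has degree $2^{g-1}$.
\end{proof}

The component field can be smaller than $E^+ \cap \Q^{\mathrm{ab}}$.

\begin{example}
Let $K = K^+(\sqrt{-1})$ with $K^+$ real and cyclic of degree $6$. The CM types correspond to the subsets of $\Z/6\Z$, and we take $\{0,1,3\}$. Its six translates are distinct and none is its complement, so $E^+ = K^+$. Every embedding of $K$ lies in three of these six types. Sending them to $1$ and the other types to $0$ gives a $\gal_{\Q(\sqrt{-1})}$-equivariant map $\Lambda \ra \Z$ with $\omega \mapsto 3$. By Lemma \ref{TESTS}a) and Theorem \ref{MAIN}b), $\Omega_A$ is the cubic subfield of $K^+$.
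\end{example}

\subsection{Proof of Theorem \ref{SECOND}}
a) The stabilizer of $\Phi$ is a copy of $S_g$. The only nontrivial character of $\{\pm 1\} \wr S_g$ that is trivial on it is the product of the signs, which cuts out $\Q(\sqrt{\disc K})$. This character takes $c$ to $(-1)^g$. So $E^+ \cap \Q^{\mathrm{ab}}$ is $\Q$ for odd $g$ and is $\Q(\sqrt{\disc K})$ for even $g$. Apply Theorem \ref{MAIN}b) and Proposition \ref{DISC}.

b) If $A$ is isogenous to a square, then $E^+ = \Q$. Otherwise $K$ is a product of two distinct imaginary quadratic fields, or a quartic field that is not biquadratic. In both cases $\disc K$ is not a square, and Proposition \ref{DISC} applies.

c) If $A$ is simple, then $K$ is a field, and $\Gal(\Omega_A/\Q)$ is an abelian quotient of a transitive group of degree $2g$. Lucchini, Sabatini and Spiga proved that an abelian quotient of a transitive group of degree $n \geq 2$ has order at most $4^{n/\sqrt{\log_2 n}}$ \cite{LSS}. This gives the upper bound.

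For the lower bound we use groups of the kind constructed by Kov\'acs and Newman \cite{KN}. Write $g = 3^{k+1}$, let $B = \F_3^k$, and let $J$ be the augmentation ideal of $\F_3[B] \cong \F_3[x_1,\ldots,x_k]/(x_1^3,\ldots,x_k^3)$. The group $P = J^k \rtimes B \subseteq \F_3 \wr B$ acts faithfully and transitively on the $g$ points of $\F_3 \times B$. It has the abelian quotient $J^k/J^{k+1}$. The dimension of this quotient is the middle coefficient of $(1+t+t^2)^k$, which is $\gg 3^k/\sqrt{k}$.

By the Scholz--Reichardt theorem, every finite $3$-group is a Galois group over $\Q$ \cite[Thm. 2.1.1]{SerreTopics}. Choose such a field for $P$. It is totally real, since its degree is odd. Let $K^+$ be the fixed field of a point stabilizer, and put $K = K^+(\sqrt{-1})$. The CM types of $K$ correspond to the subsets of $\F_3 \times B$, and we take $(\{0\} \times B) \cup \{(1,0)\}$.

An element of $P$ preserving this set preserves $\F_3 \times \{0\}$, so it lies in $J^k$, and then it is trivial. The set and its complement have different sizes. So $E^+$ is the Galois closure of $K^+$, and Theorem \ref{MAIN}b) gives $[\Omega_A:\Q] = \# P^{\mathrm{ab}}$. Finally, every CM subfield of $K$ contains $\sqrt{-1}$ and has index a power of $3$. Our set has $3^k+1$ elements, so the type is not induced from a proper CM subfield. Hence $A$ is simple. \qed

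\section{Frobenius Tori and Kummer Classes}
\noindent
From now on $A_{/F}$ is any nonzero abelian variety, of dimension $g$. Let $\Gamma_{\ell}$ be the image of its $\ell$-adic representation $\rho_{\ell}$. Let $G_{\ell}$ and $\cG_{\ell}$ be the Zariski closures of $\Gamma_{\ell}$ over $\Q_{\ell}$ and over $\Z_{\ell}$. For Theorem \ref{NONCM} we may enlarge $F$, and after doing so we have the following known facts.
\begin{itemize}
\item[(M1)] Each $G_{\ell}$ is connected and reductive, of rank $d$ independent of $\ell$. It contains the scalars, and its commutant is $\End(A_{\overline{F}}) \otimes \Q_{\ell}$. The group $\Gamma_{\ell}$ is open in $G_{\ell}(\Q_{\ell})$ \cite{Bogomolov}, \cite{Faltings}, \cite{SerreIV}.
\item[(M2)] We have $\Gamma = \prod_{\ell} \Gamma_{\ell}$ \cite{Serre13}.
\item[(M3)] For all large $\ell$, the group scheme $\cG_{\ell}$ is reductive and $[\cG_{\ell}(\Z_{\ell}):\Gamma_{\ell}]$ is bounded independently of $\ell$ \cite{Wintenberger}, \cite[Thm. 1.2]{Zywina}.
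\item[(M4)] For a density one set of primes $\pp$ of $F$, the Frobenius eigenvalues at $\pp$ generate a free abelian group $X_{\pp} \subset \Qb^{\times}$ of rank $d$ \cite[Thm. 1.2]{LP97}.
\item[(M5)] The simple factors of $G_{\ell}$ have type $A$, $B$, $C$ or $D$ \cite[Cor. 5.11]{Pink}.
\end{itemize}
By (M3) we may fix a multiple $n$ of $4$ and a finite set $S$ of primes such that, for $\ell \notin S$, the group $\cG_{\ell}$ is reductive and $\Gamma_{\ell}$ contains every $n$th power in $\cG_{\ell}(\Z_{\ell})$. We include in $S$ the primes that divide $n$, ramify in $F$ or lie below a place of bad reduction.

Let $w$ be the scalar cocharacter of $G_{\ell}$, and let $m$ be the multiplier character of a polarization. We write $m$ also for the induced map on cocharacters, so $m(w) = 2$. Since $m \circ \rho_{\ell}$ is the cyclotomic character, it maps every inertia group above $\ell \notin S$ onto $\Z_{\ell}^{\times}$. Put
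\[ \Sigma \coloneqq \{\ell \mid \Z_{\ell}^{\times} \not\subseteq \Gamma_{\ell}\}. \]
By (M1) and (M2), it suffices to show that $\Sigma$ has density zero, and that $\Sigma$ is finite when $\End(A_{\overline{F}}) = \Z$.

Call $\pp$ \textbf{good} if it has degree one, lies above a prime $p \notin S$ and is as in (M4). Good primes have density one. Let $T_{\pp}$ be the $\Q$-torus with character group $X_{\pp}$. Let $Y_{\pp}$ be its cocharacter group, and let $\gamma_{\pp} \in T_{\pp}(\Q)$ be the tautological point. For $\ell \neq p$, the element $\rho_{\ell}(\Fr_{\pp})$ is semisimple. It generates a Zariski dense subgroup of a maximal torus of $G_{\ell}$, and we identify this pair with $((T_{\pp})_{\Q_{\ell}},\gamma_{\pp})$. The character $m$ becomes $p \in X_{\pp}$. Since $\alpha \overline{\alpha} = p$ for every eigenvalue $\alpha$, we have
\begin{equation}
\label{WEIGHT}
y + cy = m(y)w \qquad (y \in Y_{\pp}).
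\end{equation}

For a connected reductive group $G$, let $\pi_1(G)$ be the quotient of the cocharacter group of a maximal torus by the coroot lattice. As a Galois module it does not depend on the torus, and it is unchanged by inner twisting. The map below is a finite version of the standard abelianization map of Kottwitz and Borovoi.

\begin{lemma}
\label{DELTA}
Let $\ell \notin S$. There is a homomorphism $\delta: G_{\ell}(\Q_{\ell}) \ra H^1(\Q_{\ell},\pi_1(G_{\ell}) \otimes \mu_n)$ with the following properties.
\begin{itemize}
\item[a)] On a maximal torus $T$ with cocharacter group $Y$, it is the Kummer map $T(\Q_{\ell}) \ra H^1(\Q_{\ell},Y \otimes \mu_n)$ followed by the projection.
\item[b)] On $\cG_{\ell}(\Z_{\ell})$ its values are unramified and its kernel is contained in $\Gamma_{\ell}$.
\end{itemize}
Moreover, $m(\Gamma_{\ell} \cap \cT(\Z_{\ell})) = \Z_{\ell}^{\times}$ for every maximal torus $\cT$ of $\cG_{\ell}$.
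\end{lemma}
\begin{proof}
Write $\cG = \cG_{\ell}$, and let $Q \subseteq Y$ be the coroot lattice. For $j \in \{1,n\}$, let $\cG^{(j)} \ra \cG$ be the central isogeny of reductive group schemes corresponding to the sublattice $jY + Q$. It is finite \'etale with kernel $\pi_1(G_{\ell}) \otimes \mu_j$. Let $\delta$ be the connecting map for $j = n$. The $n$th power map of $T$ factors through the preimage of $T$ in $\cG^{(n)}$, which gives a). The fiber over a point of $\cG(\Z_{\ell})$ is finite \'etale over $\Z_{\ell}$. So its class is unramified, and if the class is trivial then the point lifts to $\cG^{(n)}(\Z_{\ell})$.

Let $\cG^{\simc}$ be the simply connected cover of the derived group. Lifting the $j$th power map of $\cT$ gives a surjection $\cG^{\simc} \rtimes \cT \ra \cG^{(j)}$. Its kernel is a torus, because the map $Q \oplus Y \ra Q + jY$ on cocharacters is onto. By Lang's theorem and Hensel's lemma, the surjection is onto on $\Z_{\ell}$-points. So the image of $\cG^{(j)}(\Z_{\ell})$ in $\cG(\Z_{\ell})$ is the product of the image of $\cG^{\simc}(\Z_{\ell})$ and $\cT(\Z_{\ell})^j$.

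The group $\cG^{\simc}(\F_{\ell})$ is generated by unipotent elements, so $\cG^{\simc}(\Z_{\ell})$ is generated by pro-$\ell$ subgroups. Their elements are $n$th powers, so the image of $\cG^{\simc}(\Z_{\ell})$ lies in $\Gamma_{\ell}$. Now $j = n$ gives b), and $j = 1$ gives $m(\Gamma_{\ell} \cap \cT(\Z_{\ell})) = m(\Gamma_{\ell}) = \Z_{\ell}^{\times}$.
\end{proof}

\section{Connectedness Away from a Set of Density Zero}

\begin{proof}[Proof of Theorem \ref{NONCM}a)]
For a good prime $\pp$, choose $t \in T_{\pp}(\Qb)$ with $t^n = \gamma_{\pp}$. Let $k_{\pp}(\sigma) = \sigma(t)/t$ be the Kummer cocycle, with values in $T_{\pp}[n] = Y_{\pp} \otimes \mu_n$, written additively. It factors through the Galois field $N_{\pp} = \Q(\mu_n,X_{\pp}^{1/n})$, whose degree is at most $C \coloneqq (2g)! \, n^{d+1}$. Call $\sigma \in \gal_{\Q}$ \textbf{$\pp$-scalar} if
\[ k_{\pp}(\sigma) \in w \otimes \zeta + (\sigma-1)T_{\pp}[n] \]
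for some generator $\zeta$ of $\mu_n$. This depends only on the restriction of $\sigma$ to $N_{\pp}$.

\smallskip\noindent
Step 1: \emph{Let $\ell \notin S \cup \{p\}$ be unramified in $N_{\pp}$. If some Frobenius element $\sigma$ at $\ell$ is $\pp$-scalar, then $\ell \notin \Sigma$.}

For a finite unramified module $M$, evaluation at $\sigma$ identifies the unramified classes in $H^1(\Q_{\ell},M)$ with $M/(\sigma-1)M$. Taking $M = \mu_n$, we see that $\zeta$ corresponds to a generator $z$ of $\Z_{\ell}^{\times}/\Z_{\ell}^{\times n}$. Taking $M = T_{\pp}[n]$, we see that $\gamma_{\pp} z^{-1}$ has trivial Kummer class at $\ell$. By Lemma \ref{DELTA} it lies in $\Gamma_{\ell}$. So $\Gamma_{\ell}$ contains $z$, and it also contains $\Z_{\ell}^{\times n}$.

\smallskip\noindent
Step 2: \emph{Let $B \supseteq \Q(\mu_n)$ be a Galois number field. There is a good $\pp$ such that every $\sigma_0 \in \Gal(B/\Q)$ has a $\pp$-scalar extension.}

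Choose distinct primes $q(\sigma_0) \notin S$, unramified in $B$, such that $\sigma_0$ is a Frobenius element at $q(\sigma_0)$. Fix a good prime $\pp_0$. Choose a further prime $q \notin S$, not below $\pp_0$, that splits completely in $B(X_{\pp_0})$. Then $G_q$ is split, so $\cG_q$ has a split maximal torus.

Consider the regular semisimple elements of $\Gamma_q$ that lie in a split maximal torus and have as multiplier a primitive root modulo $q$. They form an open set, which is nonempty by the last assertion of Lemma \ref{DELTA} and the openness of $\Gamma_q$. By (M2) and Chebotarev's theorem, there is a good $\pp$, not above any of the chosen primes, such that $\rho_q(\Fr_{\pp})$ lies in this set and $\rho_{q(\sigma_0)}(\Fr_{\pp}) \equiv 1 \pmod{q(\sigma_0)}$ for all $\sigma_0$.

The prime $q$ splits completely in $B' = B(X_{\pp})$, and $p$ is a primitive root modulo $q$. So a Frobenius element $\tau_0$ at $q$ lies in $\gal_{B'}$ and multiplies $p^{1/n}$ by a generator $\zeta$ of $\mu_n$. In other words, $k_{\pp}(\tau_0) = y \otimes \zeta$ with $m(y) \equiv 1 \pmod{n}$. On $\gal_{B'}$ the cocycle $k_{\pp}$ is a $\gal_{\Q}$-equivariant homomorphism. Put $\tau = \tau_0 c \tau_0^{-1} c^{-1} \in \gal_{B'}$. Since $c$ inverts $\zeta$, equation (\ref{WEIGHT}) gives
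\[ k_{\pp}(\tau) = (y + cy) \otimes \zeta = w \otimes \zeta. \]

At $q(\sigma_0)$, the element $\gamma_{\pp}$ topologically generates a pro-$q(\sigma_0)$ group, so it is an $n$th power in the torus. Hence $k_{\pp}$ is a coboundary on the decomposition groups at $q(\sigma_0)$, and $\sigma_0$ has an extension $\sigma$ with $k_{\pp}(\sigma) \in (\sigma-1)T_{\pp}[n]$. Then $\tau \sigma$ is a $\pp$-scalar extension of $\sigma_0$.

\smallskip\noindent
Step 3: Put $B_1 = \Q(\mu_n)$. Given $B_j$, choose $\pp_j$ by Step 2 and put $B_{j+1} = B_j N_{\pp_j}$. Each element of $\Gal(B_j/\Q)$ has at most $C$ extensions to $B_{j+1}$, and at least one of them is $\pp_j$-scalar. So the proportion of elements of $\Gal(B_{j+1}/\Q)$ that are $\pp_i$-scalar for no $i \leq j$ is at most $(1-1/C)^j$. By Step 1 and Chebotarev's theorem, this bounds the upper density of $\Sigma$. Let $j \ra \infty$.
\end{proof}

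\section{Abelian Varieties with Endomorphism Ring $\Z$}
\noindent
Throughout this section $\End(A_{\overline{F}}) = \Z$. By (M1), the rational Tate module $V_{\ell}$ is absolutely irreducible and the center of $G_{\ell}$ is the group of scalars. Over $\Qb_{\ell}$, the representation $V_{\ell}$ is a tensor product of nontrivial irreducible representations of the simple factors of the Lie algebra.

\subsection{Root systems}

\begin{lemma}
\label{INERTIA}
Let $v$ be a place of $F$ above $\ell \notin S$. The inertia group at $v$ has nontrivial image in at most one $\Q_{\ell}$-simple factor of $G_{\ell}^{\ad}$.
\end{lemma}
\begin{proof}
The Hodge--Tate cocharacter at $v$ has two weights on $V_{\ell}$. If it were nontrivial on two geometric simple factors, it would have at least three weights on the tensor product. So for all but one $\Q_{\ell}$-simple factor, the Lie algebra is a crystalline representation with all Hodge--Tate weights zero. Such a representation is unramified, and an adjoint group acts faithfully on its Lie algebra.
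\end{proof}

Let $\pp$ be good. We need a substitute for $G_{\ell}$ at $\ell = p$. Since $F_{\pp} = \Q_p$, the functor $D_{\mathrm{cris}}$ is a $\Q_p$-valued fiber functor on the representations of $G_p$. Its automorphism group $G_p'$ is an inner form of $G_p$, and the crystalline Frobenius is a point of $G_p'(\Q_p)$. The inverse of this point acts on $D_{\mathrm{cris}}(V_p)$ through the Frobenius endomorphism of the reduction. So it is semisimple with the usual eigenvalues \cite{KM}. We thereby identify $(T_{\pp})_{\Q_p}$ with a maximal torus of $G_p'$.

By Lemma \ref{INERTIA}, there is a $\Q_p$-simple factor $H_0$ of $G_p^{\ad}$ such that every other factor $H$ is unramified at $\pp$. Let $H_0'$ and $H'$ be the corresponding factors of $(G_p')^{\ad}$, and let $\breve{\Q}_p$ be the completed maximal unramified extension of $\Q_p$. For an unramified representation $V$ we have $D_{\mathrm{cris}}(V) \otimes \breve{\Q}_p = V \otimes \breve{\Q}_p$, and the inverse crystalline Frobenius corresponds to $\Fr_{\pp}$. This proves:
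\begin{itemize}
\item[($*$)] For $H \neq H_0$, there is an isomorphism $H' \ra H$ over $\breve{\Q}_p$ that carries the image of $\gamma_{\pp}$ into the image of $\cG_p(\Z_p)$.
\end{itemize}

Every embedding $\iota: \Qb \ra \Qb_q$ with $q \notin S$ now gives a root system $R_{\iota} \subset X_{\pp}$ and a coroot lattice $Q_{\iota} \subset Y_{\pp}$. They come from $G_q$ if $q \neq p$ and from $G_p'$ if $q = p$. Call a root \textbf{short} if it has minimal length in its irreducible component. We use the conventions $A_1 = B_1$, $C_2 = B_2$ and $A_3 = D_3$. The short roots of $A_k$, $B_k$, $C_k$ and $D_k$ form systems of type $A_k$, $A_1^k$, $D_k$ and $D_k$ respectively.

\begin{lemma}
\label{SHORT}
The system of short roots of $R_{\iota}$, with its coroots, is independent of $\iota$ and is $\gal_{\Q}$-stable. Let $I$ be its set of irreducible components. For every $\iota: \Qb \ra \Qb_p$, each $\gal_{\Q}$-orbit on $I$ contains a component belonging to $H_0'$. In particular, all the components have the same type.
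\end{lemma}
\begin{proof}
The automorphisms of $X_{\pp}$ that permute the Frobenius eigenvalues form a finite group. It contains the image of $\gal_{\Q}$ and the Weyl group of every $R_{\iota}$. Fix an inner product invariant under it. The coroot of $\alpha$ is then $2(\alpha,\cdot)/(\alpha,\alpha)$.

Since the center is the group of scalars, each $R_{\iota}$ generates the lattice $X^0 = \ker(w: X_{\pp} \ra \Z)$, and so do its short roots. They exhibit $X^0$ as an orthogonal sum of rescaled root lattices of types $A$ and $D$. These lattices are indecomposable, and their minimal vectors are their roots. A positive definite lattice has a unique decomposition into indecomposable orthogonal summands. So $X^0$ determines the short roots, which proves the first assertion.

A root $\alpha$ is an algebraic number that is a unit away from $p$ and has all archimedean absolute values $1$. It is not a root of unity, since $X_{\pp}$ is torsion-free. By Kronecker's theorem, some conjugate of $\alpha$ is not a unit at $\iota$. By ($*$), the roots of the factors other than $H_0'$ are units at $\iota$. This proves the second assertion. The third follows because the geometric factors of $H_0'$ are isomorphic.
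\end{proof}

Denote the common type by $R_0$. It can be read off from any $G_q$ with $q \notin S$, so it does not depend on $\pp$.

\subsection{A reciprocity law}
For a good $\pp$, define the finite $\gal_{\Q}$-module
\[ \Pi_{\pp} \coloneqq Y_{\pp} \Big/ \Bigl( nY_{\pp} + \sum_{\iota} Q_{\iota} \Bigr). \]
The multiplier induces a map $m: \Pi_{\pp} \ra \Z/n\Z$. Let $\kappa_{\pp} \in H^1(\Q,\Pi_{\pp} \otimes \mu_n)$ be the image of the Kummer class of $\gamma_{\pp}$.

Locally at each $q \notin S$, including $q = p$, the module $\Pi_{\pp}$ is a quotient of $\pi_1(G_q)$, so it is unramified. Its order is at most $n^d$. By Hermite's theorem, the $\Pi_{\pp}$ fall into finitely many isomorphism classes. Fix a Galois number field $L_0 \supseteq F(\mu_n)$ such that $\gal_{L_0}$ acts trivially on all of them. For $L \supseteq L_0$ we have $H^1(L,\Pi_{\pp} \otimes \mu_n) = \Pi_{\pp} \otimes L^{\times}$.

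Given a Galois number field $L \supseteq L_0$ and a positive integer $D$, call $a \in \Z_L$ \textbf{admissible} if $a \equiv 1 \pmod{D}$ and $\PP = (a)$ is a prime above a good prime $\pp$, with $p$ split completely in $L$. Primes have positive density in every ray class. So every invertible residue class modulo an integer prime to $D$ contains an admissible element.

\begin{prop}
\label{RECIPROCITY}
There is a positive integer $D$ with the following property. Let $L$ be a Galois number field containing $L_0(A[D])$, and let $a \in \Z_L$ be admissible. Put $\nu = (1 \otimes \ord_{\PP})(\res_L \kappa_{\pp}) \in \Pi_{\pp}$. Then $m(\nu) = 1$, and the classes $\kappa_{\pp}$ and $\cores_{L/\Q}(\nu \otimes a)$ agree over $\Q_{\ell}$ for every prime $\ell$.
\end{prop}
\begin{proof}
Let $S_0$ consist of $S$ and the primes that ramify in $L_0$. For each of the finitely many modules $\Pi_{\pp} \otimes \mu_n$, only finitely many classes in $H^1$ are unramified outside $S_0$. So there is a finite set $S_1$ of primes such that any of these classes that is locally trivial at $S_1$ is locally trivial at all primes. Put $D = 4n \prod_{q \in S_1} q$.

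The multiplier takes $\kappa_{\pp}$ to the Kummer class of $p$, so $m(\nu) = \ord_{\PP}(p) = 1$. Put $u = \kappa_{\pp} - \cores_{L/\Q}(\nu \otimes a)$. It suffices to show that $u$ is unramified outside $S_0$ and locally trivial at $S_1$.

Let $q \notin S_0 \cup \{p\}$. Then $\kappa_{\pp}$ is unramified at $q$ by Lemma \ref{DELTA}. So is the second term, which equals $\cores_{L_0/\Q}(\nu \otimes N_{L/L_0}(a))$.

At $p$ we have $L_{\PP} = \Q_p$. The second term restricts over $L$ to $\sum_{\sigma} \sigma \nu \otimes \sigma a$, summed over $\Gal(L/\Q)$, and its valuation at $\PP$ is $\nu$. So $u$ is unramified at $p$.

Let $q \in S_1$. Then $q \neq p$, and both $a$ and $\rho_q(\Fr_{\PP})$ are congruent to $1$ modulo $D$. The series $\exp(\frac{1}{n} \log x)$ provides $n$th roots of these elements in $(L \otimes \Q_q)^{\times}$ and in $T_{\pp}(\Q_q)$ respectively. So both terms of $u$ vanish at $q$.
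\end{proof}

\subsection{Proof of Theorem \ref{NONCM}b)}
Fix $D$ and $L$ as in Proposition \ref{RECIPROCITY}. We take $L$ to contain the finitely many quadratic extensions of $F$ that are unramified at the finite places outside $S$. Let $\ell \notin S$ be prime to $D$ and unramified in $L$. We must show that $\ell \notin \Sigma$, with finitely many exceptions.

We first record a criterion. Let $G^{\flat}$ be the product of those factors of $G_{\ell}^{\ad}$ whose fundamental group is not killed by $2$.
\begin{itemize}
\item[($**$)] If $h \in \Gamma_{\ell}$ has trivial image in $G^{\flat}$, then the scalar $m(h)$ lies in $\Gamma_{\ell}$.
\end{itemize}
To see this, consider the endomorphism $\beta(y) = 2y - m(y)w$ of $\pi_1(G_{\ell})$. The kernel of the surjection $\operatorname{pr}: \pi_1(G_{\ell}) \ra \pi_1(G_{\ell}^{\ad})$ is $\Z w$, so $(m,\operatorname{pr})$ is injective. It takes $\beta(y)$ to $(0,2\operatorname{pr}(y))$. Hence $\beta$ factors through $\pi_1(G^{\flat})$.

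Now $\delta(h^2 m(h)^{-1}) = \beta_* \delta(h)$, and $\delta$ is compatible with the analogous connecting map for $G^{\flat}$. Both statements hold on maximal tori by Lemma \ref{DELTA}a), and hence everywhere by continuity. For $h$ as in ($**$) we get $\delta(h^2 m(h)^{-1}) = 0$, and Lemma \ref{DELTA}b) proves ($**$).

By (M5) and Lemma \ref{SHORT}, there are three cases.

\smallskip\noindent
\textbf{Case 1}: Suppose that $R_0 = A_1$, or $R_0 = D_k$ with $k \geq 4$ even. Every simple factor then has type $B_j$, $C_k$ or $D_k$, so $G^{\flat}$ is trivial. By ($**$) we have $\Z_{\ell}^{\times} = m(\Gamma_{\ell}) \subseteq \Gamma_{\ell}$.

\smallskip\noindent
\textbf{Case 2}: Suppose that $R_0 = A_k$ with $k \neq 1,3$. All roots are short, so $Q_{\iota}$ is independent of $\iota$. Thus $\Pi_{\pp}$ is locally $\pi_1(G_{\ell})/n\pi_1(G_{\ell})$.

Let $z \in \Z_{\ell}^{\times}$, and let $L^c$ be the subfield of $L$ fixed by $c$. Since $\ell$ is unramified in $L^c$, there is $b \in (\Z_{L^c} \otimes \Z_{\ell})^{\times}$ of norm $z$. Choose an admissible $a \equiv b \pmod{\ell}$, so that $a/b$ is an $n$th power in $L \otimes \Q_{\ell}$. Over $\Q_{\ell}$, Proposition \ref{RECIPROCITY}, the projection formula and (\ref{WEIGHT}) give
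\[ \delta(\gamma_{\pp}) = \cores_{L/\Q}(\nu \otimes b) = \cores_{L^c/\Q}((\nu + c\nu) \otimes b) = \cores_{L^c/\Q}(w \otimes b) = w \otimes z = \delta(z). \]
So $z \in \Gamma_{\ell}$ by Lemma \ref{DELTA}b).

\smallskip\noindent
\textbf{Case 3}: Suppose that $R_0 = D_k$ with $k \geq 3$ odd. The geometric simple factors are indexed by $I$. Each has type $C_k$ or $D_k$, and which one it has might depend on $\ell$. The self-dual irreducible representations of $D_k$ are orthogonal when $k$ is odd, whereas $V_{\ell}$ is symplectic. So some factor has type $C_k$.

It suffices to show that, for large $\ell$, \emph{every $\Q_{\ell}$-simple factor of $G_{\ell}^{\ad}$ is ramified at some place above $\ell$}. Indeed, suppose that a factor of type $C_k$ is ramified at $v \mid \ell$. By Lemma \ref{INERTIA}, the inertia group at $v$ has trivial image in $G^{\flat}$. Its multipliers fill $\Z_{\ell}^{\times}$, so ($**$) gives $\ell \notin \Sigma$.

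Step 1: We attach a quadratic character to each factor. The adjoint groups of types $C_k$ and $D_k$ have fundamental groups $\Z/2\Z$ and $\Z/4\Z$, so each has a unique connected double cover. The quotient of $Y_{\pp}$ by $w$ and the coroots of the short roots is $(\Z/4\Z)^I$. Reducing modulo $2$ gives a $\gal_{\Q}$-equivariant map $\epsilon: Y_{\pp} \ra \F_2^I$. For every $\iota$ its kernel is $2Y_{\pp} + \Z w + Q_{\iota}$, so $\epsilon$ factors through $\Pi_{\pp}$.

A $\Q_{\ell}$-simple factor $H$ is the restriction of scalars of an absolutely simple group over an unramified extension $k_H/\Q_{\ell}$. The double cover gives a connecting map
\[ \epsilon_H: H(\Q_{\ell}) \ra k_H^{\times}/k_H^{\times 2}. \]
As in Lemma \ref{DELTA}, it takes unit values on the image of $\cG_{\ell}(\Z_{\ell})$, and the classes $\epsilon_H(\gamma_{\pp})$ are the components of $\epsilon_* \kappa_{\pp}$ over $\Q_{\ell}$. In particular $\epsilon_H \circ \rho_{\ell}$ is a character of $\gal_F$ of order at most $2$.

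If $H$ is unramified at all places above $\ell$, this character is unramified outside $S$, so it is trivial on $\gal_L$. It is therefore enough to find an admissible $a$, prime to $\ell$, with $\epsilon_H(\gamma_{\pp}) \neq 1$ for all $H$.

Step 2: Let $a$ be admissible, and let $\iota: \Qb \ra \Qb_p$ induce $\PP$. The group $\gal_L$ acts trivially on $I$, and $p$ splits completely in $L$. So the $\Q_p$-simple factors are absolutely simple, and $H_0'$ corresponds to a single $i_0 \in I$. By Lemma \ref{SHORT}, $\gal_{\Q}$ is transitive on $I$.

By ($*$), the image of $\gamma_{\pp}$ in every other factor lifts to the double cover over $\breve{\Q}_p$. So the corresponding component of $\epsilon_* \kappa_{\pp}$ has even valuation, and $\epsilon(\nu)$ vanishes away from $i_0$. On the other hand $\epsilon(\nu) \neq 0$, because $m(\nu)$ is odd and $m$ is even on $\ker \epsilon$. Thus $\epsilon(\nu)$ is the basis vector indexed by $i_0$.

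Let $F_a \subseteq L$ be the fixed field of the stabilizer of $i_0$. Shapiro's lemma identifies $H^1(\Q,\F_2^I)$ with $F_a^{\times}/F_a^{\times 2}$, and it takes $\cores_{L/\Q}(\epsilon(\nu) \otimes a)$ to $N_{L/F_a}(a)$. For $a$ prime to $\ell$, the factors $H$ correspond to the primes of $F_a$ above $\ell$. By Proposition \ref{RECIPROCITY}, $\epsilon_H(\gamma_{\pp})$ is the square class of $N_{L/F_a}(a)$ at the prime corresponding to $H$.

Step 3: We claim that there is a subfield $F_1 \subseteq L$ such that, for all but finitely many $\ell$, every class in $(\Z_L/\ell \Z_L)^{\times}$ contains an admissible $a$ with $F_a = F_1$. Suppose not. For each of the finitely many subfields $F' \subseteq L$, we can then choose a prime $\ell(F') \nmid D$ and an invertible class modulo $\ell(F')$ that contains no admissible $a$ with $F_a = F'$. We may take these primes to be distinct. Some admissible $a$ lies in all the chosen classes, and $F' = F_a$ gives a contradiction.

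Since $\ell$ is unramified in $L$, the norm $(\Z_L/\ell \Z_L)^{\times} \ra (\Z_{F_1}/\ell \Z_{F_1})^{\times}$ is surjective. So for large $\ell$ there is an admissible $a$, prime to $\ell$ and with $F_a = F_1$, whose norm is a nonsquare at every prime of $F_1$ above $\ell$. By Step 2 we have $\epsilon_H(\gamma_{\pp}) \neq 1$ for all $H$, as required. \qed

\begin{thebibliography}{LSS21}

\bibitem[Bo80]{Bogomolov} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}. C. R. Acad. Sci. Paris 290 (1980), 701--703.

\bibitem[BC20]{BC} A. Bourdon and P.L. Clark, \emph{Torsion points and Galois representations on CM elliptic curves}. Pacific J. Math. 305 (2020), 43--88.

\bibitem[Cl22]{Clark} P.L. Clark, \emph{CM elliptic curves: volcanoes, reality and applications, Part I}. arXiv:2212.13316.

\bibitem[CS22]{CS} P.L. Clark and F. Saia, \emph{CM elliptic curves: volcanoes, reality and applications, Part II}. arXiv:2212.13327.

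\bibitem[Fa83]{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}. Invent. Math. 73 (1983), 349--366.

\bibitem[GM23]{GM} A. Galateau and C. Mart\'inez, \emph{Homoth\'eties explicites des repr\'esentations $\ell$-adiques}. J. Th\'eor. Nombres Bordeaux 35 (2023), 567--590.

\bibitem[KM74]{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}. Invent. Math. 23 (1974), 73--77.

\bibitem[KN88]{KN} L.G. Kov\'acs and M.F. Newman, \emph{Generating transitive permutation groups}. Quart. J. Math. Oxford 39 (1988), 361--372.

\bibitem[La65]{Lang} S. Lang, \emph{Division points on curves}. Ann. Mat. Pura Appl. 70 (1965), 229--234.

\bibitem[LP92]{LP92} M. Larsen and R. Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}. Invent. Math. 107 (1992), 603--636.

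\bibitem[LP97]{LP97} M. Larsen and R. Pink, \emph{A connectedness criterion for $\ell$-adic Galois representations}. Israel J. Math. 97 (1997), 1--10.

\bibitem[Lo15]{Lombardo} D. Lombardo, \emph{Galois representations attached to abelian varieties of CM type}. arXiv:1506.04734.

\bibitem[LSS21]{LSS} A. Lucchini, L. Sabatini and P. Spiga, \emph{A subexponential bound on the cardinality of abelian quotients in finite transitive groups}. Bull. Lond. Math. Soc. 53 (2021), 1711--1716.

\bibitem[Mi06]{MilneADT} J.S. Milne, \emph{Arithmetic duality theorems}. Second edition, 2006.

\bibitem[Mi07]{MilneCM} J.S. Milne, \emph{The fundamental theorem of complex multiplication}. arXiv:0705.3446.

\bibitem[Pi98]{Pink} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}. J. Reine Angew. Math. 495 (1998), 187--237.

\bibitem[Sa24]{Saia} F. Saia, \emph{CM points on Shimura curves via QM-equivariant isogeny volcanoes}. Pacific J. Math. 332 (2024), no. 2; arXiv:2212.12635.

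\bibitem[Se00]{SerreIV} J.-P. Serre, \emph{{\OE}uvres, Vol. IV}, nos. 133--138. Springer, 2000.

\bibitem[Se08]{SerreTopics} J.-P. Serre, \emph{Topics in Galois theory}. Second edition, A K Peters, 2008.

\bibitem[Se13]{Serre13} J.-P. Serre, \emph{Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques}. Comment. Math. Helv. 88 (2013), 541--554.

\bibitem[Wi02]{Wintenberger} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}. J. Reine Angew. Math. 553 (2002), 1--16.

\bibitem[Zy19]{Zywina} D. Zywina, \emph{An effective open image theorem for abelian varieties}. arXiv:1910.14171.

\end{thebibliography}

\end{document}
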